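# Undecidable subgroup membership in hyperbolic lattices of dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every arithmetic lattice, and every cubulated cocompact lattice, in $\mathrm{Isom}(\mathbb H^n)$ with $n\ge4$ has a finitely generated subgroup with undecidable membership problem. The same method gives a one-relator group with undecidable subgroup membership problem. It also gives a hyperbolic group with a finitely generated free subgroup whose distortion has no recursive bound.

## 1. Introduction

A group is *LERF* if all its finitely generated subgroups are separable. Lattices in $\mathrm{Isom}(\mathbb H^n)$ are LERF for $n\le 3$, by work of Scott, Agol and Wise. Sun [S1, S2] and Bogachev–Slavich–Sun [BSS] proved that no arithmetic lattice with $n\ge4$ is LERF, and Sun also treated reflection groups and hybrid lattices. These proofs all use totally geodesic 3-manifolds. Sun asked, and [BSS] conjecture, that no lattice with $n\geq4$ is LERF.

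In a finitely presented group, membership in a finitely generated separable subgroup is decidable. Failure of LERF is much weaker than undecidability. For example, non-geometric 3-manifold groups are not LERF [S1], yet their membership problem is decidable [FW]. Rips [Ri] constructed hyperbolic groups with undecidable membership problem, but to my knowledge no real hyperbolic lattice was known to have this property.

Call a cocompact lattice *cubulated* if some finite-index subgroup acts properly and cocompactly on a CAT(0) cube complex.

**Theorem A.** *Let $n\ge4$, and let $\Gamma<\mathrm{Isom}(\mathbb H^n)$ be a lattice that is either arithmetic, or cocompact and cubulated. Then $\Gamma$ has a finitely generated subgroup whose membership problem is undecidable.*

This subgroup is not separable, and its distortion is not bounded by any recursive function. In particular:

- An arithmetic lattice in $\mathrm{Isom}(\mathbb H^n)$, such as $\mathrm{SO}^+(n,1;\mathbb Z)$, has decidable membership problem if and only if $n\le3$.
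- No cubulated closed hyperbolic manifold of dimension at least four has LERF fundamental group. No totally geodesic submanifold is needed.

Wise conjectures that all closed hyperbolic manifolds are cubulated [W2]. Theorem A reduces the closed case of Sun's question to that conjecture. It does not settle the question for arbitrary lattices.

The method has two further applications. We write $x^y=y^{-1}xy$.

**Theorem B.** *The one-relator group $\langle a,s\mid [a,a^{(a^s)}]=1\rangle$ has a finitely generated free subgroup with undecidable membership problem.*

The subgroup membership problem for one-relator groups is a long-standing problem, recorded as open in [GL]. Gray [Gr] had proved undecidability for submonoids.

**Theorem C.** *There is a hyperbolic group $F_r\rtimes\mathbb Z$ with a finitely generated free subgroup whose membership problem is undecidable.*

The subgroups in Rips's construction are not finitely presented. The largest distortion I know of previously for a finitely presented subgroup of a hyperbolic group is Ackermannian [BDR].

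**Method.** Sun, following Rubinstein–Wang and Liu, glues together fibres of nearby fibrations. We show that such gluings can realize a Collatz-type permutation with a non-recursive orbit. This makes a double coset $P\langle t\rangle$ undecidable. A second fibred group containing $t$ then converts the double coset into a subgroup.

The scheme "counter machine, double coset, subgroup" appears in Kazachkov's recent proof [Ka] that the right-angled Artin group of the pentagon has undecidable membership problem. There the second factor of the double coset is free of rank two, and the conversion uses an element centralizing it. This is impossible in a hyperbolic group, which is why we need a cyclic second factor.

Sections 2 and 3 contain the algebra and prove Theorems B and C. Sections 4 and 5 give a geometric criterion. Sections 6 and 7 verify it for the lattices of Theorem A.

## 2. Collatz permutations

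Let $I$ be a finite set. We call $\{i\}\times\mathbb Z$ a *line* and $\{i\}\times(r+a\mathbb Z)$, with $a\geq1$, a *progression*. A *Collatz map* of $I\times\mathbb Z$ is a map given, on each of finitely many disjoint progressions, by a formula
$$(i,r+ak)\longmapsto(j,s+bk),\qquad k\in\mathbb Z,$$
with $a,b\ge1$. The next proof combines the Minsky–Conway encoding [Mi, Co] with the tree traversal used in reversible computation [LMT].

**Lemma 2.1.** *Some bijective Collatz map has a non-recursive orbit.*

*Proof.* Take a deterministic counter machine with state set $Q$ such that the set of $j$ for which it halts from $(q_0;j,0,\dots,0)$ is not recursive [Mi]. We may assume that it empties its counters before entering the halting state $q_h$, and then idles there.

Encode $(q;c_1,c_2,\dots)$ as $(q,3^{c_1}5^{c_2}\cdots)$, using odd primes only. One step of the machine is an everywhere defined Collatz map of $Q\times\mathbb Z$. Let $F$ be this map followed by doubling of the integer coordinate.

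On $X=Q\times(\mathbb Z\setminus\{0\})$, the map $F$ raises the 2-adic valuation by one. Consider the graph with edges $\{x,Fx\}$. The points $(q_0,3^j)$ and $(q_h,1)$ lie in the same component exactly when their forward orbits meet, that is, exactly when the machine halts on input $j$.

Number the progressions defining $F$. This orders each finite set $F^{-1}(y)$. Define $T$ on $\{\downarrow,\uparrow\}\times Q\times\mathbb Z$ by
$$T(\downarrow,y)=\begin{cases}(\downarrow,x)&\text{if $x$ is first in }F^{-1}(y),\\(\uparrow,y)&\text{if }F^{-1}(y)=\emptyset,\end{cases}$$
$$T(\uparrow,x)=\begin{cases}(\downarrow,x')&\text{if $x'$ is next after $x$ in }F^{-1}(Fx),\\(\uparrow,Fx)&\text{if $x$ is last in }F^{-1}(Fx).\end{cases}$$
Each case is defined by congruences and given by increasing affine maps, so $T$ is a Collatz map. Each point has exactly one preimage.

For $y\in X$, induction on the 2-adic valuation shows that iterating $T$ leads from $(\downarrow,y)$ to $(\uparrow,y)$, passing through $(\downarrow,x)$ and $(\uparrow,x)$ for every $x\in F^{-1}(y)$. So the orbits of $T$ over $X$ are exactly the sets $\{\downarrow,\uparrow\}\times(\text{a component})$. The orbit of $(\uparrow,q_h,1)$ is therefore not recursive. ∎

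**Lemma 2.2.** *Let $\varepsilon>0$ and $d\ge1$. There are a finite set $I$, positive multiples $p_i,q_i$ of $d$ with $|q_i/p_i-1|<\varepsilon$ for $i\in I$, and a permutation $\tau$ of $I\times\mathbb Z$ with a non-recursive orbit, such that*
$$\tau(i,x)=(j,y)\quad\Longrightarrow\quad\tau(i,x+p_ik)=(j,y+q_jk)\ \text{ for all }k\in\mathbb Z.\tag{1}$$

*Proof.* Rescale the map of Lemma 2.1 by an integer $D>1/\varepsilon$. We get a permutation $T$ of $I_0\times D\mathbb Z$ with pieces
$$e:\ (i_e,r_e+a_ek)\mapsto(j_e,s_e+b_ek),\qquad a_e,b_e\ge D.$$
Let $M$ be a common multiple of all $a_e,b_e$. Put $p_i=q_i=M$ for $i\in I_0$.

For each $e$, add two finite rows of new lines. Choose their moduli so that $p_i,q_i\ge D$, $|p_i-q_i|\le1$, and $p_i=q_{i'}$ whenever $i'$ follows $i$ in a row. The first row begins with $q=M$ and ends with $p=a_e$. The second begins with $q=b_e$ and ends with $p=M$.

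Define a partial map $\tau$ as follows. It moves $r_e+a_e\mathbb Z$ from line $i_e$ into the first row and along it, one line at a time, without changing the integer coordinate. It passes to the second row by the formula for $e$. It then moves $s_e+b_e\mathbb Z$ along the second row and into line $j_e$, again without changing the coordinate. Between consecutive lines of a row, extend $\tau$ by the identity on all of $\mathbb Z$.

This partial map is injective and satisfies (1). Its first return map to $I_0\times D\mathbb Z$ is $T$. Hence it has a bi-infinite orbit that is not recursive.

Rescale by $d$ to obtain divisibility. For each line, add another with $p$ and $q$ interchanged, so that $\sum p_i=\sum q_i$. There are now equally many progressions $\{i\}\times(r+p_i\mathbb Z)$ outside the domain and progressions $\{j\}\times(s+q_j\mathbb Z)$ outside the image. Matching them by increasing affine maps extends $\tau$ to the required permutation. ∎

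## 3. From fibred groups to undecidable subgroups

Call a subgroup $P\le G$ *undecidable* if it is finitely generated and there are $c,\nu\in G$ such that $\{k\in\mathbb Z:c^k\nu c^{-k}\in P\}$ is not recursive. Membership in $P$ is then undecidable in every finitely generated group containing $G$.

A homomorphism to $\mathbb Z$ or $\mathbb Q$ *fibres* a finitely generated group $B$ if its restriction to $B$ is nonzero and has finitely generated kernel. This is an open condition on rational classes [BNS], and it passes to finite-index subgroups.

**Lemma 3.1.** *Let $\psi:G\to\mathbb Z$ fibre $X\le G$, and let $c\in X$ satisfy $\psi(c)\neq0$.*

1. *If $\psi$ fibres $Y\le G$ and $c\in Y$, then $\psi$ fibres $\langle X,Y\rangle$.*
2. *If $t\in G$ and $c^t\in X$, then $\psi$ fibres $\langle X,t\rangle$.*

*Proof.* Pull $\psi$ back to the abstract amalgam or HNN extension over $\langle c\rangle$. The kernel acts on the Bass–Serre tree with finitely many orbits of edges and with finitely generated vertex stabilizers. So it is finitely generated, and it maps onto the kernel in question. ∎

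**Proposition 3.2.** *Let $G=H*_{\langle t\rangle}H'$, where*
$$H=\langle A,t\mid t^{-1}et=\theta(e),\ e\in E\rangle$$
*is an HNN extension. Assume the following.*

1. *There are homomorphisms $\varphi,\beta:A\to\mathbb Z$ with $\beta(e)=0$ and $\beta(\theta e)=\varphi(\theta e)=\varphi(e)$ for all $e\in E$.*
2. *The class $\varphi$ fibres a finitely generated subgroup $B\le A$, and some $c\in E$ satisfies $c,\theta(c)\in B$ and $\varphi(c)\ne0$.*
3. *The element $t$ normalizes a nontrivial finitely generated subgroup $N\le H'$ with $N\cap\langle t\rangle=1$.*

*Then $G$ has an undecidable subgroup. If $B=A$ and $E=\langle c\rangle$, this subgroup is a free product of $N$, a free group, and finitely many finitely generated kernels of nonzero maps $B\to\mathbb Z$.*

*Proof.* Write $\varphi(E)=d\mathbb Z$ with $d\geq 1$. Choose $\varepsilon$ so that $\varphi+u\beta$ fibres $B$ for all rational $|u|<\varepsilon$. Apply Lemma 2.2, and let $\omega$ be a point with non-recursive orbit. Put
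$$\chi_i=\frac{p_i}{d}\,\varphi+\frac{q_i-p_i}{d}\,\beta:\ A\to\mathbb Z .$$
Each $\chi_i$ fibres $B$. For $e\in E$ we have $\chi_i(e)=p_i\varphi(e)/d$ and $\chi_i(\theta e)=q_i\varphi(e)/d$. By (1), the formulas
$$(i,x)\cdot a=(i,x+\chi_i(a))\quad(a\in A),\qquad (i,x)\cdot t=\tau(i,x)$$
respect the relations $et=t\theta(e)$. So they define a right action of $H$ on $I\times\mathbb Z$.

The abstract HNN extension $H_0=\langle B,t\mid c^t=\theta(c)\rangle$ maps to $H$. Let $P_0$ be the stabilizer of $\omega$ in $H_0$. The group $\langle c\rangle$ acts freely on $I\times\mathbb Z$ with finitely many orbits. Hence $P_0$ acts on the Bass–Serre tree of $H_0$ with trivial edge stabilizers and finitely many orbits of edges. Its vertex stabilizers are conjugates of the groups $\ker(\chi_i|_B)$. Thus $P_0$ is a finite free product of such kernels and a finitely generated free group. Its image $P\le H$ is the stabilizer of $\omega$ in $\langle B,t\rangle$.

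For $h\in\langle B,t\rangle$, we have $h\in P\langle t\rangle$ if and only if $\omega h$ lies in the $\tau$-orbit of $\omega$. The set $\omega\langle B,t\rangle$ contains this orbit and is a finite union of progressions $\omega x\langle c\rangle$. So for some $x\in\langle B,t\rangle$,
$$\{k: xc^k\in P\langle t\rangle\}\quad\text{is not recursive.}\tag{2}$$

By normal forms, $\langle H,N\rangle=H*_{\langle t\rangle}(N\rtimes\langle t\rangle)$. This group retracts onto $H$, and the kernel is the free product of the groups $hNh^{-1}$ over all cosets $h\langle t\rangle\in H/\langle t\rangle$. Let $M$ be the free product of those factors with $h\in P\langle t\rangle$. Then $P^+:=\langle P,N\rangle$ equals $M\rtimes P$. For $1\ne\nu\in N$ and $h\in H$, it follows that
$$h\nu h^{-1}\in P^+\iff h\in P\langle t\rangle .$$
By (2), $x^{-1}P^+x$ is undecidable.

The orbit of $\omega$ is infinite, so $P\cap\langle t\rangle=1$ and $P^+\cong P*N$. If $B=A$ and $E=\langle c\rangle$, then $P=P_0$. ∎

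**Proof of Theorem B.** Put $t=a^s$ and $b=a^t$. The group is an HNN extension, with stable letter $s$, of
$$H=\langle a,b,t\mid[a,b]=1,\ a^t=b\rangle .$$
It therefore contains $H*_{\langle t\rangle}H^s$. Take $A=B=\langle a,b\rangle\cong\mathbb Z^2$, $E=\langle a\rangle$ and $c=a$. Put $\varphi(a)=\varphi(b)=\beta(b)=1$ and $\beta(a)=0$. Since $\langle t,b^s\rangle=A^s\cong\mathbb Z^2$, we may take $N=\langle b^s\rangle$. Proposition 3.2 gives an undecidable subgroup that is a free product of infinite cyclic groups. ∎

**Proof of Theorem C.** Hyperbolic groups $F\rtimes\mathbb Z$, with $F$ non-abelian free of finite rank, exist and are virtually special [HaW, Ag2]. Passing to a finite-index subgroup, we obtain such a group $B$ with $b_1(B)\ge2$.

Let $\varphi_0:B\to\mathbb Z$ be the projection. Choose $c,c'$ independent in $H_1(B;\mathbb Q)$ with $\varphi_0(c)=\varphi_0(c')=1$. They generate non-conjugate maximal cyclic subgroups. Put $H=\langle B,t\mid c^t=c'\rangle$. Let $G$ be the amalgam of $H$ with a second copy $H'$ of $B$, identifying $t$ with the copy of $c$.

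Both $H$ and $G$ are hyperbolic by the combination theorem [BF]. Extend $\varphi_0$ to $G$ by $\varphi_0(t)=1$ and by $\varphi_0$ on the second copy. Bass–Serre theory shows that its kernel is $F*\mathbb Z*F$, so $G\cong F_r\rtimes\mathbb Z$.

Apply Proposition 3.2 with $A=B$, $E=\langle c\rangle$, $\varphi$ a suitable multiple of $\varphi_0$, and $N$ the fibre of $H'$. The class $\beta$ exists because $c$ and $c'$ are independent. Every finitely generated kernel of a nonzero map $B\to\mathbb Z$ is free: it is finitely presented by coherence [FH], so it has cohomological dimension one by Bieri's theorem [Bi]. The undecidable subgroup is therefore free. ∎

## 4. Convex cocompact subgroups

From now on $\Gamma<\mathrm{Isom}^+(\mathbb H^n)$ is discrete and torsion-free. For Theorem A this is achieved by passing to a finite-index subgroup.

We use the ball model, with centre $o$ and boundary sphere $\mathbb S$. Write $|\gamma|=d(o,\gamma o)$, write $(\gamma|\gamma')$ for the Gromov product of $\gamma o$ and $\gamma'o$ at $o$, and write $\Lambda$ for limit sets. If $J,B\le\Gamma$ are convex cocompact, so is $J\cap B$, and [SS]
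$$\Lambda(J\cap B)=\Lambda(J)\cap\Lambda(B).\tag{3}$$

Call a subgroup *good* if it is convex cocompact and virtually compact special. We use the following results.

- Convex cocompact subgroups of a good group are good and separable in it. In a compact special good group they are retracts of finite-index subgroups [HW].
- Good groups are virtually RFRS [Ag1].
- A convex cocompact group is good if it splits as a finite graph of good groups with convex cocompact edge groups [W1, Theorem 13.3].

Let $J,B$ be convex cocompact and $D=J\cap B$. There is a constant $C$ such that
$$(b|j)\le C\quad\text{whenever } j\in J \text{ and } b\in B\text{ is shortest in }Db.\tag{4}$$
Indeed, these points $bo$ lie in the Dirichlet domain of $D$. Its closure contains no conical limit point of $D$, so by (3) it misses $\Lambda(B)\cap\Lambda(J)$.

The next lemma is a variant of the combination theorems of [Gi, BC].

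**Lemma 4.1.** *Let $J$ be convex cocompact, let $B_1,\dots,B_r$ be good, and put $D_\alpha=J\cap B_\alpha$. Suppose that for $j\in J$,*
$$\Lambda(B_\alpha)\cap j\Lambda(B_{\alpha'})\subset\Lambda(J)\quad\text{unless }\alpha=\alpha'\text{ and }j\in D_\alpha.\tag{5}$$
*Let $B'_\alpha\le B_\alpha$ be finite-index subgroups containing $D_\alpha$, with $|b|>R$ for all $b\in B'_\alpha\setminus D_\alpha$. (They exist for every $R$, by separability.)*

*For large $R$, the group $\langle J,B_1',\dots,B'_r\rangle$ is convex cocompact and is the amalgam of $J$ with the $B'_\alpha$ along the $D_\alpha$. For large $R$ its limit set also lies within any prescribed distance of $\Lambda(J)\cup\bigcup_\alpha J\Lambda(B_\alpha)$.*

*Proof.* Call $b\in B_\alpha$ *minimal* if it is shortest in $D_\alpha bD_\alpha$. Then (4) applies to both $b$ and $b^{-1}$. Call $(\alpha,j,\alpha')$ *admissible* unless $\alpha=\alpha'$ and $j\in D_\alpha$.

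We claim that $(b|jb')$ is uniformly bounded for minimal $b\in B_\alpha$, $b'\in B_{\alpha'}$ and admissible $(\alpha,j,\alpha')$. By (4), $(j|jb')\ge|j|-C$ and $(b|j)\le C$. So hyperbolicity gives a bound when $|j|$ is large. For each of the finitely many remaining $j$, unboundedness would give a point of $\Lambda(B_\alpha)\cap j\Lambda(B_{\alpha'})$ that is a limit of minimal elements of $B_\alpha$. This point lies in $\Lambda(J)$ by (5), contradicting (4).

An element of the abstract amalgam outside $J$ can be written as
$$w=j_0b_1j_1\cdots b_mj_m,\qquad m\ge1,$$
with $b_i\in B'_{\alpha_i}\setminus D_{\alpha_i}$ minimal and each $(\alpha_i,j_i,\alpha_{i+1})$ admissible. Consider the broken geodesic through $y_0=o$ and the points $y_i=j_0b_1\cdots j_{i-1}b_io$.

By (4), its $i$-th segment has length at least $|j_{i-1}|+|b_i|-2C$. Also $(b_i^{-1}\,|\,b_i^{-1}j_{i-1}^{-1})\ge R-C$, while $(b_i^{-1}|j_ib_{i+1})$ is bounded by the claim. So for large $R$ the Gromov products at the corners are bounded independently of $R$. By (4), appending the last step $j_m$ also causes only bounded cancellation.

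The local-to-global principle now gives a constant $C'$, independent of large $R$, with
$$|w|\ge\sum|j_i|+\sum|b_i|-mC',\qquad (w|j_0b_1)\ge R-C'.$$
For $R>2C'$, the first inequality shows that the amalgam injects and that its orbit map is a quasi-isometric embedding. The point $j_0b_1o$ is far from $o$ and within bounded distance of the convex hull of $j_0\Lambda(B_{\alpha_1})$. So by the second inequality, $wo$ is close to $j_0\Lambda(B_{\alpha_1})$ in the Euclidean metric of the ball. ∎

**Lemma 4.2.** *Let $Q_1,\dots,Q_r$ be good, and let $U\subset\mathbb S$ be an open set containing their limit sets. There is a good subgroup with limit set in $U$ that contains a finite-index subgroup of each $Q_i$.*

*Proof.* By induction it suffices to treat two groups $J,B$. Put $D=J\cap B$, and apply (4) with the roles of $J$ and $B$ exchanged.

If $j$ is shortest in $jD$, then $j\Lambda(B)$ lies within Euclidean distance $O(e^{-|j|})$ of $jo$. So the sets $j\Lambda(B)$ accumulate only on $\Lambda(J)$, and $j\Lambda(B)\subset U$ for all but finitely many cosets $jD$. If $j$ is shortest in $DjD$, then in addition $jo$ stays away from $\Lambda(B)$. So $j\Lambda(B)\cap\Lambda(B)=\emptyset$ for all but finitely many double cosets $DjD$.

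By separability, some finite-index $J'\le J$ contains $D$ and avoids all exceptional cosets and double cosets other than $D$. Then $J',B$ satisfy (5), and $\Lambda(J)\cup J'\Lambda(B)$ is a compact subset of $U$. Apply Lemma 4.1. ∎

We also need to fibre several subgroups at once.

**Lemma 4.3.** *Let $G$ be good. Let $\mathcal B$ be a finite union of conjugacy classes of infinite finitely generated subgroups $B\leq G$ with $b_1^{(2)}(B)=0$. There are a compact special finite-index subgroup $G_1\le G$ and a map $\varphi:G_1\to\mathbb Z$ that fibres $B\cap G_1$ for every $B\in\mathcal B$.*

*Proof.* Intersecting everything with a finite-index subgroup, we may assume that $G$ is compact special and RFRS. Let $\mathcal D(G)$ be its Linnell skew field.

Kielak [Ki, Theorem 5.2] proves the following. Let $C_*$ be a complex of free $\mathbb QG$-modules, finitely generated in degrees $p\le1$, with $H_p(\mathcal D(G)\otimes C_*)=0$ for $p\le1$. Then there are a finite-index subgroup $G_1$ and a nonempty open set of $\varphi\in H^1(G_1;\mathbb R)$ such that
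$$H_p\big(\widehat{\mathbb QG_1}^{\pm\varphi}\otimes_{\mathbb QG_1}C_*\big)=0\quad\text{for }p\le1.$$
Here the hat denotes the Novikov ring. We may take $\varphi$ integral.

For one $B$ in each conjugacy class, take a free $\mathbb QB$-resolution of $\mathbb Q$ that is finitely generated in degrees at most one, and induce it to $G$. Let $C_*$ be the direct sum of these complexes. Kielak's hypothesis holds because $b_0^{(2)}(B)=b_1^{(2)}(B)=0$.

By the double coset formula, every $B_1=B\cap G_1$ with $B\in\mathcal B$ has $H_p(B_1;\widehat{\mathbb QG_1}^{\pm\varphi})=0$ for $p\le1$. Restricting supports shows that $\widehat{\mathbb QB_1}^{\pm\varphi}$ is a direct summand of this $B_1$-module, so its homology vanishes too. Degree zero gives $\varphi|_{B_1}\neq0$. Degree one gives finite generation of the kernel, by Sikorav's theorem (see [Ki] or [FIK, §2]). ∎

## 5. The two-chain criterion

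A *block* is a pair $K\le\widehat K$ of subgroups of $\Gamma$, where $\widehat K$ is good and $K$ is finitely generated and non-elementary with $b_1^{(2)}(K)=0$.

For non-amenable $K$, the last condition is equivalent to $H^1(K,\ell^2K)=0$, and also to the vanishing of $H^1$ with coefficients in any multiple of $\ell^2K$ [BV]. If $K$ and $K'$ satisfy it and $K\cap K'$ is infinite, then so does $\langle K,K'\rangle$; compare [PT]. Indeed, in an affine action with linear part $\ell^2\langle K,K'\rangle$, both groups have a fixed point, while $K\cap K'$ has at most one.

Let $g\in\Gamma$ be loxodromic and put $\mathbb S_g=\mathbb S\setminus\mathrm{Fix}(g)$. A *$g$-chain* is a sequence of blocks $K_i\le\widehat K_i$, $1\le i\le m$, such that

- $\Lambda(\widehat K_i)\subset\mathbb S_g$ for all $i$;
- $K_i\cap K_{i+1}$ is infinite for all $i$, where $K_{m+1}=gK_1g^{-1}$.

Its *support* is $\bigcup_{i}\bigcup_{k\in\mathbb Z}g^k\Lambda(\widehat K_i)$.

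**Theorem 5.1.** *If $\Gamma$ contains two $g$-chains with disjoint supports, then $\Gamma$ has an undecidable subgroup.*

*Proof.* **Step 1: reduction to chains of length one.** The supports have disjoint compact images in $\mathbb S_g/\langle g\rangle$. So they have disjoint $g$-invariant open neighbourhoods in $\mathbb S_g$.

Given one of the chains, Lemma 4.2 provides a good group $A$, with limit set in the corresponding neighbourhood, that contains a finite-index subgroup of each $\widehat K_i$. Put $B=\langle K_1\cap A,\dots,K_m\cap A\rangle$. Then $B\le A$ is a block, and it forms a $g$-chain of length one.

Choose $l$ so that, for both chains, $g^k\Lambda(A)\cap\Lambda(A)=\emptyset$ when $|k|>l$. The conjugates of $B\le A$ by $1,g,\dots,g^{l-1}$ form a $g^l$-chain. Merge this chain in the same way, inside a sufficiently small neighbourhood of the union of its limit sets, and replace $g$ by $g^l$.

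We now have the following configuration. The element $g$ acts by the unit shift on a graph consisting of two bi-infinite lines. There is a $g$-equivariant family of blocks $B_v\le A_v$ indexed by the vertices, with limit sets in $\mathbb S_g$. For adjacent $u,v$, the group $B_u\cap B_v$ is infinite. For distinct non-adjacent $u,v$, the sets $\Lambda(A_u)$ and $\Lambda(A_v)$ are disjoint.

**Step 2: a graph of groups.** For an edge $e=uv$ put $E_e=A_u\cap A_v$. The sets $\Lambda(E_e)$ are nonempty and pairwise disjoint. Choose, equivariantly, pairwise disjoint compact neighbourhoods $U_e\subset\mathbb S_g$ of them, such that $U_e$ meets $\Lambda(A_v)$ only if $v\in e$.

By residual finiteness, we can choose finite-index subgroups $E'_e\le E_e$, equivariantly, whose nontrivial elements map $\mathbb S\setminus U_e$ into $U_e$. By Lemma 4.1, applied to $\langle g\rangle$ and one edge group from each line, we can also arrange that
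$$J=\langle g,E'_e\ (\text{all }e)\rangle=\Big(\mathop{\ast}_eE'_e\Big)\rtimes\langle g\rangle$$
and that $J$ is convex cocompact. Let $D_v$ be the free product of the two groups $E'_e$ with $v\in e$.

Suppose that $w\in\ast_eE'_e$ and that $w\Lambda(A_v)$ meets $\Lambda(A_u)$. We claim that $w\in D_uD_v$. From the reduced word for $w$, delete initial letters belonging to edges at $u$ and final letters belonging to edges at $v$. If a nonempty word remained, ping-pong would show that it maps $\Lambda(A_v)$ into some $U_e$ with $u\notin e$. This is impossible, and the claim follows.

Consequently, for $j=wg^k\in J$, the set $\Lambda(A_u)\cap j\Lambda(A_v)$ is empty or is a $D_u$-translate of $\Lambda(E_e)$ for an edge $e$ at $u$, unless $g^kv=u$ and $w\in D_u$. Such a translate is a proper subset of $\Lambda(A_u)$, and it lies in $\Lambda(J)$. Hence $J\cap A_v=D_v$, and (5) holds for $J$ and one vertex group from each line.

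Lemma 4.1 now gives an equivariant family of finite-index subgroups $A'_v\le A_v$ containing $D_v$ such that
$$G:=\langle g,A'_v\ (\text{all }v)\rangle=(L_1*L_2)\rtimes\langle g\rangle .$$
Here $L_1$ and $L_2$ are the amalgams of the $A'_v$ over the $E'_e$ along the two lines. The group $G$ is good, being a convex cocompact amalgam of good groups over convex cocompact subgroups. Replace each $B_v$ by $B_v\cap A'_v$.

**Step 3: the characters.** Choose, equivariantly, an infinite cyclic subgroup of $B_u\cap B_v$ for each edge $uv$. Apply Lemma 4.3 to these cyclic groups and the $B_v$. We get $\varphi:G_1\to\mathbb Z$ that fibres every $B_v\cap G_1$ and is nonzero on $B_u\cap B_v\cap G_1$ for every edge $uv$.

Number the vertices of the first line by $\mathbb Z$, with $g$ acting by $i\mapsto i+1$. Let $E_i'$ be the edge group between $i-1$ and $i$. The subgroup $(E_0'\cap G_1)*(E'_1\cap G_1)$ is undistorted in $D_0$, hence convex cocompact. So it is a retract of a finite-index subgroup $G_2\le G_1$.

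Denote intersection with $G_2$ by a bar. The retraction gives a map $\beta_0:G_2\to\mathbb Z$ that equals $\varphi$ on $\bar E'_0$ and vanishes on $\bar E'_1$. Choose $r\ge1$ with $t=g^r\in G_2$.

By normal forms, the groups $\bar A'_i$ generate their amalgam over the $\bar E'_i$. Therefore $H=\langle t,\bar A'_i\ (i\in\mathbb Z)\rangle$ is the HNN extension of
$$A=\bar A'_0*_{\bar E'_1}\cdots*_{\bar E'_{r-1}}\bar A'_{r-1}$$
with $E=\bar E'_r$ and $\theta(e)=t^{-1}et\in\bar E'_0$. Define $\beta:A\to\mathbb Z$ to be $\beta_0$ on $\bar A'_0$ and zero on the other factors. This gives hypothesis 1 of Proposition 3.2.

By Lemma 3.1, $\varphi$ fibres $B=\langle\bar B_0,\dots,\bar B_{r-1}\rangle$. Choose $c\in\bar B_{r-1}\cap\bar B_r\le E$ with $\varphi(c)\ne0$. Then $\theta(c)\in\bar B_0$. This gives hypothesis 2.

Put $H'=L_2\rtimes\langle t\rangle$, so that $\langle H,H'\rangle=H*_{\langle t\rangle}H'$. The same construction on the second line gives a non-elementary subgroup $X\le \bar L_2$ fibred by $\varphi$, and $c'\in X$ with $c'^{\,t}\in X$ and $\varphi(c')\neq0$. Add to $\varphi$ a multiple of the projection $G\to\langle g\rangle\cong\mathbb Z$ to obtain $\psi$ with $\psi(t)\ne0$. Since $\psi=\varphi$ on $X$, Lemma 3.1 shows that $N=\ker(\psi|_{\langle X,t\rangle})$ is finitely generated. It is nontrivial because $X$ is non-elementary. This gives hypothesis 3, and Proposition 3.2 applies. ∎

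In both applications we use the following observation. A loxodromic $g\in\mathrm{Isom}^+(\mathbb H^n)$ lies in a one-parameter group $(g^u)_{u\in\mathbb R}$. Thin invariant neighbourhoods of two distinct orbits give disjoint open sets in $\mathbb S_g$, each invariant under all $g^u$. We call them *tubes*. It suffices to find a $g$-chain supported in each tube.

## 6. Cubulated lattices

Let $\Gamma$ be cocompact and cubulated, with $n\ge4$. By Agol's theorem [Ag2] we may assume that $\Gamma$ acts freely on a CAT(0) cube complex $X$ with compact special quotient. Fix a continuous equivariant map $\mathbb H^n\to X$. It is a quasi-isometry and identifies $\partial X$ with $\mathbb S$.

### Construction of small blocks

Let $\xi\in\mathbb S$, and let $U$ be a small round ball about $\xi$. A combinatorial geodesic ray to $\xi$ crosses infinitely many hyperplanes. By uniform quasiconvexity and local finiteness, only finitely many of them have $\xi$ as a limit point. The half-spaces that the ray enters are convex and recede from the base point, so their limit sets shrink to $\xi$.

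Choose such a hyperplane $W$ and half-space $\mathfrak h$ with $\xi\in\Lambda(\mathfrak h)\setminus\Lambda(W)$ and $\Lambda(\mathfrak h)\subset U$. The stabilizer $C$ of $W$ is convex cocompact, with $\Lambda(C)=\Lambda(W)$. The limit sets of the two half-spaces cover $\mathbb S$ and intersect in $\Lambda(W)$. So the component $\Omega$ of $\mathbb S\setminus\Lambda(C)$ containing $\xi$ satisfies $\overline\Omega\subset\Lambda(\mathfrak h)\subset U$.

Let $Y$ be the closed 1-neighbourhood of the convex hull of $\Lambda(C)$. Outward normal rays identify $\partial Y$ with $\mathbb S\setminus\Lambda(C)$, and $\mathbb H^n\setminus Y$ with $\partial Y\times(0,\infty)$. Let $\Sigma\subset\partial Y$ correspond to $\Omega$, and put $\mathcal E=\Sigma\times(0,\infty)$. Nearest-point projection to $Y$ extends continuously to the closed ball, and we have:

**(6)** The set $\mathcal E\cup\Omega$ is open in the closed ball. The frontier of $\mathcal E$ in $\mathbb H^n$ is $\Sigma$. At infinity, $\mathcal E$ accumulates only on $\overline\Omega$, and $\Sigma$ accumulates at every point of $\partial\Omega$.

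For any $R$, separability of $C$ gives a finite-index subgroup $\Gamma_R\ge C$ with $d(Y,\gamma Y)>R$ for all $\gamma\in\Gamma_R\setminus C$. Let $Z$ be the component of $\mathbb H^n\setminus\Gamma_R\operatorname{int}(Y)$ containing $\Sigma$, and let $K$ be its stabilizer in $\Gamma_R$. Then $Z/K$ is a compact manifold with boundary, so $K$ is finitely generated. It is non-elementary, since its limit set contains the infinite set $\partial\Omega$. We do not claim that $K$ is convex cocompact.

**Lemma 6.1.** *For large $R$, we have $b_1^{(2)}(K)=0$.*

*Proof.* We adapt Pansu's flow argument [Pa]. Let $\rho$ be the distance to $\Gamma_RY$, and let $0<s<R/8$. For $0\le u\le s$ consider two unit-speed flows:

- $\Phi_u$, on $Z\cap\{\rho\le R/4\}$, is the normal flow away from the nearest translate of $Y$.
- $\Psi_u$, on $Z\cap\{\rho\ge R/8\}$, is the map $(x,y)\mapsto(x,e^{-u}y)$ in a fixed upper half-space model.

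Both maps are injective, locally bi-Lipschitz, and take values in $Z$. Both preserve length along the flow direction and preserve its orthogonal complement.

The map $\Psi_u$ stretches orthogonal directions by $e^u$. A level set at distance $d\ge1$ from a convex set is $C^{1,1}$, with principal curvatures $\kappa\in[\tanh d,\coth d]\subset[0,2]$ almost everywhere. The map $\Phi_u$ stretches the principal directions by $\cosh u+\kappa\sinh u$. So for $\Theta=\Phi$ or $\Psi$, almost everywhere,
$$\|D\Theta_u\|\le2e^u,\qquad \operatorname{Jac}\Theta_u\ge\max\{1,(e^u/2)^{n-1}\}.$$

Let $f$ be a locally Lipschitz function on $Z$ with $df\in L^2$. Change of variables and integration along flow lines give
$$\|d(f\circ\Theta_s)\|_2^2\le2^{n+1}e^{(3-n)s}\|df\|_2^2,\qquad\|f\circ\Theta_s-f\|_2\le s\|df\|_2,$$
where the norms on the left are taken over the domain of $\Theta_s$.

Let $\chi:Z\to[0,1]$ equal $1$ where $\rho\le R/8$ and $0$ where $\rho\ge R/4$, with $|d\chi|\le8/R$. Put
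$$Mf=\chi\,(f\circ\Phi_s)+(1-\chi)\,(f\circ\Psi_s).$$
Then $Mf$ is locally Lipschitz, $\|Mf-f\|_2\le2s\|df\|_2$, and
$$\|dMf\|_2\le\Big(2^{(n+3)/2}e^{(3-n)s/2}+\frac{16s}{R}\Big)\|df\|_2 .$$
Since $n\ge4$, we can choose first $s$ and then $R$ so that the bracket is at most $1/2$. Then $M^kf-f$ converges in $L^2$ to some $h$, while $dM^kf\to0$ in $L^2$. So $d(f+h)=0$ weakly. As $Z$ is connected, $f$ differs from a constant by an $L^2$ function.

Every cocycle $K\to\ell^2K$ is the coboundary of a function $F:K\to\mathbb R$ of finite Dirichlet energy. Using an equivariant partition of unity, interpolate $F$ by a function $f$ as above that equals $F(k)$ on the $k$-translate of a fixed small ball. It follows that $F$ differs from a constant by an element of $\ell^2K$. Hence $H^1(K,\ell^2K)=0$. ∎

Groups with infinitely many ends have positive first $L^2$-Betti number. So $K$, and hence $Z$, has one end.

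**Lemma 6.2.** *For large $R$, the group $K$ lies in a good group $\widehat K$ with $\Lambda(\widehat K)\subset U$.*

*Proof.* The set $Z\cap\{\rho\ge R/3\}$ is a deformation retract of $Z$, so it is connected. For large $R$ its image in $X$ misses $\Gamma_RW$, and so lies in one component $V$ of $X\setminus\Gamma_RW$. Let $\widehat K\ge K$ be the stabilizer of $V$ in $\Gamma_R$. It acts cocompactly on the convex set $\overline V$, so it is convex cocompact and therefore good.

Consider the normal ray from $\Sigma$ to $\xi$. Its point at time $R/3$ maps into $V$. From that time on its image misses $W$, so it stays in $\mathfrak h$. Hence $V\subset\mathfrak h$ and $\Lambda(\widehat K)\subset U$. ∎

Thus $K\le\widehat K$ is a block. We call $\Omega$ its *domain*.

### Linking the blocks

**Lemma 6.3.** *Take two blocks constructed as above, with domains $\Omega,\Omega'$. Suppose that the domains intersect, that neither contains the other, and that $\overline\Omega\cup\overline{\Omega'}\ne\mathbb S$. Then $K\cap K'$ is infinite.*

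*Proof.* Suppose that $Z\cap Z'$ is bounded. The connected set $\Omega'$ contains a point of $\partial\Omega$, so $Z\cap\mathcal E'$ is unbounded by (6). Its frontier in $Z$ lies in $Z\cap\Sigma'\subset Z\cap Z'$, which is bounded. Since $Z$ has one end, $Z\setminus\mathcal E'$ is bounded.

In particular $\Sigma\setminus\mathcal E'$ is bounded, and by symmetry so is $\Sigma'\setminus\mathcal E$. The unbounded open set $\mathcal E\cup\mathcal E'$ therefore has bounded frontier, and so has bounded complement in $\mathbb H^n$. This contradicts (6), since $\overline\Omega\cup\overline{\Omega'}\ne\mathbb S$.

So there is an unbounded sequence $x_i\in Z\cap Z'$. Choose $k_i\in K$ and $k_i'\in K'$ such that $k_i^{-1}x_i$ and $k_i'^{-1}x_i$ stay bounded. By discreteness, after passing to a subsequence, $k_i^{-1}k'_i$ is constant and the $k_i$ are distinct. The elements $k_ik_1^{-1}=k_i'k_1'^{-1}$ then lie in $K\cap K'$. ∎

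**Proof of Theorem A for cubulated lattices.** Fix $1\ne g\in\Gamma$ and one of the two tubes. Let $\ell$ be an orbit of $(g^u)$ in this tube. Cover a compact fundamental arc of $\ell$ by finitely many domains, choosing the balls $U$ inside the tube.

The $\langle g\rangle$-translates of these domains cover $\ell$ and form a locally finite family in $\mathbb S_g$. The members that are maximal under inclusion form a $g$-invariant family that still covers $\ell$. Assign blocks to them equivariantly.

Since $\ell$ is connected, there is a sequence of distinct maximal members $\Omega_1,\dots,\Omega_{m+1}=g\Omega_1$ in which consecutive terms intersect. By Lemma 6.3, the blocks of $\Omega_1,\dots,\Omega_m$ form a $g$-chain. It is supported in the tube. Do the same in the other tube and apply Theorem 5.1. ∎

## 7. Arithmetic lattices

Let $\Gamma$ be arithmetic. Call a round 2-sphere in $\mathbb S$ *rational* if its stabilizer $K\le\Gamma$ acts cocompactly on the 3-plane that it bounds. Then $K$ is a closed hyperbolic 3-manifold group. It is good by [Ag2] and has $b_1^{(2)}(K)=0$, so $K\le K$ is a block. By (3), two rational spheres that meet have stabilizers with infinite intersection. So we may describe chains by sequences of rational spheres.

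**Lemma 7.1.** *If $n\in\{4,5\}$ and a rational sphere exists, then $\Gamma$ has an undecidable subgroup.*

*Proof.* The commensurator of $\Gamma$ is dense in $\mathrm{Isom}^+(\mathbb H^n)$, so rational spheres are dense among round 2-spheres. Fix a loxodromic $g\in\Gamma$, a tube, and a rational sphere $S$ in the tube.

Since $2+2\ge n-1$, each $g^uS$ meets some round 2-sphere in the tube transversely at some point. Having a transverse intersection point is an open condition on pairs of spheres. By compactness of $[0,1]$, there is a finite sequence of round spheres in the tube, from $S$ to $gS$, in which consecutive spheres have a transverse intersection point.

Perturb the intermediate spheres to be rational. This gives a $g$-chain in each tube, and Theorem 5.1 applies. ∎

Arithmetic lattices with $n\ge4$ are of three types, and those of types II and III are cocompact; see [BBKS].

### Type I: quadratic forms

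Here $\Gamma$ comes from a quadratic form over a totally real field $k$. Passing to a subform $f$ of signature $(4,1)$, we may assume $n=4$. By Lemma 7.1, it suffices to find a $k$-anisotropic subform of signature $(3,1)$. If $k\ne\mathbb Q$, every subform is anisotropic.

Suppose $k=\mathbb Q$. The even Clifford algebra of $f$ is non-split over $\mathbb R$, hence also over some $\mathbb Q_p$. Over $\mathbb Q_p$ there are two five-dimensional forms of a given determinant. One has Witt index two and split even Clifford algebra. The other contains the anisotropic quaternary form, and $f$ must be this one.

So the vectors in $\mathbb Q_p^5$ with anisotropic orthogonal complement form a nonempty open set. By weak approximation, this set contains some $v\in\mathbb Q^5$ with $f(v)>0$. The restriction of $f$ to $v^\perp$ is the required subform.

### Type II: skew-Hermitian forms

Here $n=2m-1$, and $\Gamma$ comes from a skew-Hermitian form of rank $m\ge3$ over a quaternion division algebra. Diagonalize the form. Nested subforms of ranks three and two containing the indefinite entry give an arithmetic sublattice of dimension five with a rational sphere. Lemma 7.1 applies.

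### Type III: trialitarian lattices

Here $n=7$, and $\Gamma\le\mathbf G(k)$ for an anisotropic $k$-form $\mathbf G$ of $\mathrm{PSO}_{7,1}$. The group $\mathbf G(k)$ commensurates $\Gamma$. By [BSS, §3], there are rational spheres $S,S'$ whose 3-planes meet in a geodesic. Let $K,K'$ be finite-index subgroups of their stabilizers whose Zariski closures $\mathbf L,\mathbf L'$ are connected.

Let $\mathbf H$ be the Zariski closure of $\langle K,K'\rangle$. Let $\mathbb H^d$, with $d\ge5$, be the subspace spanned by the limit set of $\langle K,K'\rangle$. Then $\mathbf H(\mathbb R)$ preserves $\mathbb H^d$ and induces all of its orientation-preserving isometries [CG]. Also $\mathbf H$ is an anisotropic reductive $k$-group, because $\mathbf G$ is anisotropic. So $\Gamma\cap\mathbf H(k)$ acts on $\mathbb H^d$ as a cocompact arithmetic lattice. If $d<7$, we are done by the previous cases. We may therefore assume $\mathbf H=\mathbf G$.

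**A generic chain.** Choose $r$ with $(\mathbf L\mathbf L')^r=(\mathbf L'\mathbf L)^r=\mathbf G$. For $(a_1,\dots,a_{2r})\in(K\times K')^r$, put $g=a_1\cdots a_{2r}$ and
$$S_i=a_1\cdots a_{i-1}S\quad(i\text{ odd}),\qquad S_i=a_1\cdots a_{i-1}S'\quad(i\text{ even}).$$
Consecutive spheres meet, and $S_{2r+1}=gS_1$.

A round 2-sphere corresponds to a nondegenerate 4-dimensional subspace of $\mathbb C^8$. Call $g$ *generic* for the sphere if a lift of $g$ to $\mathrm{SO}_8(\mathbb C)$ has distinct eigenvalues and every sum of its eigenlines is transverse to this subspace. This is a Zariski-open condition on $g$. It is nonempty because the nondegenerate 4-dimensional subspaces form a dense orbit in the Grassmannian.

The pair $(g,S_i)$ is conjugate to a pair consisting of a cyclic permutation of the product $a_1\cdots a_{2r}$ and one of $S,S'$. Each cyclically permuted product map $(\mathbf L\times\mathbf L')^r\to\mathbf G$ is surjective. Since $(K\times K')^r$ is Zariski dense in this irreducible variety, we can choose the $a_i$ so that $g$ is generic for all the $S_i$.

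The identity component of the centralizer of $g$ is then a maximal $k$-torus $\mathbf T$. Identify $\mathbb S$ with $\mathbb C^3\cup\{\infty\}$ so that $T=\mathbf T(\mathbb R)^0=\mathbb R_{>0}\times(S^1)^3$ acts by scalings and coordinate rotations, with $g\in T$. By genericity, each $S_i$ misses $\infty$ and the three complex coordinate axes, and meets each coordinate hyperplane in at most two points. In particular, the $S_i$ form a $g$-chain.

**A disjoint translate.** We claim that for all $i,j$, the compact set
$$T_{ij}=\{z\in T:zS_i\cap S_j\ne\emptyset\}$$
has measure zero. The finitely many points on coordinate hyperplanes contribute finitely many circles. Away from these hyperplanes $T$ acts freely, and its orbits are the fibres of
$$\mu(w)=[\,|w_1|^2:|w_2|^2:|w_3|^2\,].$$

The map $\mu$ is not constant on $S_i$. Otherwise, on $S_i$, each $|w_l|^2$ would be a multiple of $|w|^2$, and hence would agree with an affine function. On the affine 3-space spanned by $S_i$, the quadratic part of $|w_l|^2$ would then be a multiple of the Euclidean form. Having rank at most two, it would vanish. So every $w_l$ would be constant on $S_i$, which is absurd.

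Thus $\{(x,y)\in S_i\times S_j:\mu(x)=\mu(y)\}$ is a real algebraic set of dimension at most three. Each such pair off the coordinate hyperplanes determines $z$ semialgebraically. Since $\dim T=4$, the claim follows.

The union of the sets $g^mT_{ij}$, over $m\in\mathbb Z$ and $1\le i,j\le 2r$, is closed and has measure zero. By real approximation [PR, Theorem 7.7], some $z\in\mathbf T(k)\cap T$ lies outside it. This element commensurates $\Gamma$ and commutes with $g$. So the spheres $zS_i$ form a second $g$-chain, whose support is disjoint from that of the first. Theorem 5.1 completes the proof of Theorem A. ∎

## References

[Ag1] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).

[Ag2] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[BC] M. Baker, D. Cooper, *A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds*, J. Topol. 1 (2008).

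[BV] M. Bekka, A. Valette, *Group cohomology, harmonic functions and the first L²-Betti number*, Potential Anal. 6 (1997).

[BBKS] M. Belolipetsky, N. Bogachev, A. Kolpakov, L. Slavich, *Subspace stabilisers in hyperbolic lattices*, arXiv:2105.06897.

[BF] M. Bestvina, M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992); addendum, 43 (1996).

[Bi] R. Bieri, *Normal subgroups in duality groups and in groups of cohomological dimension 2*, J. Pure Appl. Algebra 7 (1976).

[BNS] R. Bieri, W. Neumann, R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987).

[BSS] N. Bogachev, L. Slavich, H. Sun, *Arithmetic trialitarian hyperbolic lattices are not LERF*, arXiv:2310.20611.

[BDR] N. Brady, W. Dison, T. Riley, *Hyperbolic hydra*, arXiv:1105.1535.

[CG] S. Chen, L. Greenberg, *Hyperbolic spaces*, in *Contributions to Analysis*, Academic Press, 1974.

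[Co] J. Conway, *Unpredictable iterations*, Proc. Number Theory Conf., Boulder, 1972.

[FH] M. Feighn, M. Handel, *Mapping tori of free group automorphisms are coherent*, Ann. of Math. 149 (1999).

[FIK] S. Fisher, G. Italiano, D. Kielak, *Virtual fibring of Poincaré-duality groups*, arXiv:2506.14666.

[FW] S. Friedl, H. Wilton, *The membership problem for 3-manifold groups is solvable*, Algebr. Geom. Topol. 16 (2016).

[Gi] R. Gitik, *Ping-pong on negatively curved groups*, J. Algebra 217 (1999).

[Gr] R. Gray, *Undecidability of the word problem for one-relator inverse monoids via right-angled Artin subgroups of one-relator groups*, Invent. Math. 219 (2020).

[GL] R. Gray, A. Levine, *Undecidable Diophantine problems in generalisations of one-relator groups*, arXiv:2605.30535.

[HaW] M. Hagen, D. Wise, *Cubulating hyperbolic free-by-cyclic groups: the general case*, Geom. Funct. Anal. 25 (2015).

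[HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[Ka] I. Kazachkov, *The membership problem for right-angled Artin groups and mapping class groups*, arXiv:2611.37215.

[Ki] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).

[LMT] K.-J. Lange, P. McKenzie, A. Tapp, *Reversible space equals deterministic space*, J. Comput. System Sci. 60 (2000).

[Mi] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.

[Pa] P. Pansu, *Cohomologie Lᵖ et pincement*, Comment. Math. Helv. 83 (2008).

[PT] J. Peterson, A. Thom, *Group cocycles and the ring of affiliated operators*, Invent. Math. 185 (2011).

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[Ri] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).

[S1] H. Sun, *Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups*, Duke Math. J. 168 (2019).

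[S2] H. Sun, *Geometrically finite amalgamations of hyperbolic 3-manifold groups are not LERF*, arXiv:1705.03498.

[SS] P. Susskind, G. Swarup, *Limit sets of geometrically finite hyperbolic groups*, Amer. J. Math. 114 (1992).

[W1] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Studies 209, 2021.

[W2] D. Wise, *An invitation to coherent groups*, in *What's Next?*, Ann. of Math. Studies 205, 2020.
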